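\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\mathbf t}
\newcommand{\bu}{\mathbf u}
\newcommand{\bx}{\mathbf x}
\newcommand{\bb}{\mathbf b}
\newcommand{\bj}{\mathbf j}
\newcommand{\bk}{\mathbf k}
\newcommand{\ba}{{\boldsymbol\alpha}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\title{Small deviations of the Brownian sheet:\\ the second-order term in the uniform norm}
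\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a two-term asymptotic formula for the uniform small deviations of the Brownian sheet $B$ on $[0,1]^d$. For every $d\ge2$, with $L=\log(1/\eps)$,
\[
-\log\Pp\{\norm B_\infty\le\eps\}=K_d\,\eps^{-2}L^{2d-1}\bigl(1-\gamma_dL^{-2/3}+o(L^{-2/3})\bigr).
\]
For $d\ge3$ we identify both constants and show that $\gamma_d>0$. For $d=3,4,5$ they are explicit, and $\gamma_d$ is an algebraic multiple of the first zero of the Airy function. For $d=2$ the correction vanishes and the relative error is $O(L^{-1}\log L)$. The main step is a reduction to a barrier problem for a white noise on the simplex of frequency shapes.
\end{abstract}

\section{Introduction and main results}

Let $B$ be the Brownian sheet on $[0,1]^d$, $d\ge2$, that is, the continuous Gaussian field with mean zero and $\E[B(\bx)B(\mathbf y)]=\prod_i\min(x_i,y_i)$. We study the precise asymptotics of
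\[
\phi(\eps)\coloneqq-\log\Pp\{\norm B_\infty\le\eps\},\qquad\eps\downarrow0,
\]
and write $L\coloneqq\log(1/\eps)$. The order of magnitude is known:
\begin{equation}\label{eq:order}
\phi(\eps)\asymp\eps^{-2}L^{2d-1}.
\end{equation}
The planar case is due to Talagrand~\cite{Tal94}, and the upper bound in all dimensions to Dunker, K\"uhn, Lifshits and Linde~\cite{DKLL}. The lower bound for $d\ge3$ was proved recently by Bilyk, Neumayer and Ullrich~\cite[Thm.~1.1]{BNU}, and Wengiel~\cite{Wen} gave another proof. These results, like Mourtada's general description of Gaussian small ball probabilities~\cite{Mou}, leave constant factors undetermined. Finer expansions are available in the $L_2$ norm, see Fill and Torcaso~\cite{FT}.

We determine $\phi$ up to a relative error $o(L^{-2/3})$. At this precision a second term appears, which is present exactly when $d\ge3$. Let $-\alpha_1=-2.338\ldots$ be the largest zero of the Airy function.

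\begin{theorem}\label{thm:main}
For every $d\ge2$ there are $K_d>0$ and $\gamma_d\ge0$ such that, as $\eps\downarrow0$,
\[
\phi(\eps)=K_d\,\eps^{-2}L^{2d-1}\bigl(1-\gamma_dL^{-2/3}+o(L^{-2/3})\bigr).
\]
\begin{enumerate}
\item[(i)] For $d\ge3$, the constants are given by~\eqref{eq:constants}, and $\gamma_d>0$. In particular, for $d=3$,
\[
\phi(\eps)=\frac{4096}{1125\,\pi^4}\,\eps^{-2}\Bigl(L^5-\frac{5\alpha_1}{8}L^{13/3}+o(L^{13/3})\Bigr).
\]
\item[(ii)] For $d=2$, we have $\gamma_2=0$. More precisely, $\phi(\eps)=\eps^{-2}\bigl(K_2L^3+O(L^2\log L)\bigr)$.
\end{enumerate}
\end{theorem}

\paragraph{The constants.}
Let $d\ge3$. We equip the simplex $\Delta\coloneqq\{\theta\in[0,1]^d:\sum_i\theta_i=1\}$ with the measure $d\theta=d\theta_1\cdots d\theta_{d-1}$ and put $\theta_*\coloneqq\max_i\theta_i$. The sections $\{\theta_1=\theta_*=s\}$ and $\{\theta_1=\theta_2=\theta_*=s\}$ have volumes $f(s)\coloneqq f_1(s)$ and $f_2(s)$, where
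\[
f_l(s)\coloneqq\frac1{(d-l-1)!}\sum_{l\le j\le d,\ js<1}(-1)^{j-l}\binom{d-l}{j-l}(1-js)^{d-l-1}.
\]
Let $s_*$ be the unique solution in $(1/d,1)$ of $\int_{1/d}^sf=(s-1/d)f(s)$, and set
\[
w(s)\coloneqq f(s\vee s_*)^{2/3},\qquad
\beta(s)\coloneqq-\frac{w'(s)}{w(s)},\qquad
\kappa(s)\coloneqq\frac{f_2(s)f(s\vee s_*)}{2f(s)^2}.
\]
Next, let $W_1,\dots,W_m$ be independent Brownian motions with $\Var W_i(u)=2u$. Put $S\coloneqq\sum_iW_i$ and $D(\bu)\coloneqq\sum_{i<j}(u_i-u_j)^2$. For $\beta>0$ and $\kappa\ge0$, define
\begin{equation}\label{eq:Z}
M_T\coloneqq\max_{\bu\in[0,T]^m}\Bigl(\sum_iW_i(u_i)-\kappa D(\bu)\Bigr),\qquad
Z_T\coloneqq\E\exp\Bigl(-\beta\int_0^T(M_T-S(u))\,du\Bigr),
\end{equation}
and the confinement rate $\lambda_m(\beta,\kappa)\coloneqq-\lim_{T\to\infty}T^{-1}\log Z_T$. With
\[
I\coloneqq d\int_{1/d}^1w(s)\,ds,\qquad
\Theta\coloneqq\int_{s_*}^1w(s)\,\lambda_d(\beta(s),\kappa(s))\,ds,
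\]
the constants in Theorem~\ref{thm:main}(i) are
\begin{equation}\label{eq:constants}
K_d=2^{2d-3}\pi^{2-2d}I^3,\qquad\gamma_d=2^{-2/3}\,\Theta/I.
\end{equation}
For $d=3,4,5$, the number $r=1-s_*$ is the root in $(0,1/2)$ of $(d-1)^2r^{d-2}-d(d-2)r^{d-1}=1$. Then $\kappa=0$ on $[s_*,1)$, and $\lambda_d(\beta,0)=d\alpha_1\beta^{2/3}$ by Lemma~\ref{lem:rate}. Hence, in these dimensions,
\[
K_d=\frac{2^{2d-3}r^{2d-4}z^3}{\pi^{2d-2}((d-2)!)^2},\qquad
\gamma_d=\frac{3d}{2d-3}\Bigl(\frac{d-2}3\Bigr)^{2/3}\frac{\alpha_1r^{1/3}}z,\qquad
z\coloneqq d-1-\frac{2d(d-2)}{2d-1}\,r.
\]
We do not obtain closed forms for $K_2$, or for $\gamma_d$ when $d\ge6$. Nor do we determine the exact order of the remainder for $d=2$.

\paragraph{Related methods.}
Our lower bound for $\phi$ uses an exponential of the field, with correlations counted by scales, as in~\cite{BNU}. It pairs a test function, whose linear part dominates, with the conditioned field through the Knothe--Rosenblatt coupling. This device is used by Wengiel~\cite{Wen}. Lemma~\ref{lem:transport} is a version that loses no constant, in the spirit of Talagrand's transport inequality~\cite{Tal96}. Our upper bound uses resampling in the manner of Moser and Tardos~\cite{MT}.

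The barrier problem resembles the nonhierarchical random energy model of Bolthausen and Kistler~\cite{BoKi}, and $s_*$ comes from a concave hull as in Bovier and Kurkova~\cite{BoKu}. The mechanism behind the exponent $2/3$ and the Airy zero is known from branching processes with decreasing variance, see Fang and Zeitouni~\cite{FZ}, Nolen, Roquejoffre and Ryzhik~\cite{NRR}, Maillard and Zeitouni~\cite{MZ}, and Mallein~\cite{Mal}.

Besides~\eqref{eq:order}, we use three facts about a centered Gaussian vector $X$ and closed symmetric convex sets $K,K'$. Anderson's inequality~\cite{And} states that $\Pp\{X\in K+x\}\le\Pp\{X\in K\}$. In particular, increasing the covariance decreases $\Pp\{X\in K\}$. Royen's inequality~\cite{Roy} states that $\Pp\{X\in K\cap K'\}\ge\Pp\{X\in K\}\Pp\{X\in K'\}$. Finally, Gaussian and Lebesgue measures are log-concave~\cite{Pre}.

\paragraph{Organization and notation.}
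Section~\ref{sec:barrier} solves the barrier problem. Section~\ref{sec:sheet} deduces Theorem~\ref{thm:main}(i), and Section~\ref{sec:plane} proves part~(ii) by a separate argument.

For a vector $\bt$ we write $\abs\bt\coloneqq\sum_it_i$ and $\osc\bt\coloneqq\max_it_i-\min_it_i$. Minima and positive parts of vectors are taken coordinatewise. Generic constants $C,c>0$ depend on $d$ and on auxiliary parameters fixed earlier, but never on $n$ or $\eps$. In Sections~\ref{sec:barrier} and~\ref{sec:sheet}, we assume that $d\ge3$, that $n$ is a large integer, and that $h\asymp n^{1/4}$ is an integer.

\section{A barrier problem on the simplex of shapes}\label{sec:barrier}

We think of $\theta\in\Delta$ as the shape of the frequency $(e^{n\theta_1},\dots,e^{n\theta_d})$. Put
\[
A_\bt\coloneqq\{\theta\in\Delta:\theta_i\le t_i\text{ for all }i\},\qquad A_s\coloneqq A_{(s,\dots,s)}.
\]
A field with shapes in $A_\bt$ is nearly constant on each of about $e^{n\abs\bt}$ boxes. In Section~\ref{sec:sheet} we can correct it on slightly fewer than $e^n$ boxes at negligible cost. The critical probability for an event that depends on these shapes is therefore $e^{-n(\abs\bt-1)}$.

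Let $\rho(\theta)\coloneqq1/f(\theta_*\vee s_*)$ and $d\mu\coloneqq\rho\,d\theta$. We regard $w$ as the function $w(\theta_*)=\rho^{-2/3}$ on $\Delta$. By the definition of $s_*$, and since $\rho\asymp(1-\theta_*)^{2-d}$,
\begin{equation}\label{eq:boundary}
\int_\Delta w\,d\mu=\int_\Delta\rho^{1/3}d\theta=I,\qquad
\int_{\{\min_i\theta_i\le Ch/n\}\cup\{\theta_*\ge1-2n^{-1/2}\}}\rho^{1/3}d\theta=O(n^{-3/4}).
\end{equation}
Let $\Xi$ be a centered Gaussian white noise on $\Delta$ with $\Var\Xi(A)=2n\mu(A)$. The first result bounds a linear functional of $\Xi$ outside subcritical events.

\begin{prop}\label{prop:cover}
Let $\eta>0$ and let $n$ be large. There are a function $w_n$ on $\Delta$ with $w\le w_n\le C$ and at most $n^C$ pairs $(\bt,E)$ with the following properties. In each pair, $\bt\in[s_*,1]^d$, the event $E$ is determined by $\Xi|_{A_\bt}$, and $\Pp(E)\le\exp(-n(\abs\bt-1)-n^{0.3})$. Outside all these events,
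\[
\Bigl|\int w_n\,d\Xi\Bigr|\le M\coloneqq2nI-(\Theta-\eta)n^{1/3}.
\]
\end{prop}

For the dual statement, let $\bb\in\N^{d-1}$ with $\abs\bb h\le n$. The cell
\[
\Delta_\bb\coloneqq\{\theta\in\Delta:(b_i-1)h<n\theta_i\le b_ih\text{ for }i<d\}
\]
has volume $\mathsf v\coloneqq(h/n)^{d-1}$. Let $\mathcal B$ index the cells on which $\min_i\theta_i\ge h/n$ and $\theta_*\le1-n^{-1/2}$. For $\bb\in\mathcal B$, put
\[
y_\bb\coloneqq\mathsf v^{-1/2}\int_{\Delta_\bb}(2n\rho)^{-1/2}\,d\Xi,\qquad
a_\bb\coloneqq\mathsf v^{-1/2}\int_{\Delta_\bb}(2n\rho)^{1/2}\,d\theta.
\]
The $y_\bb$ are independent standard Gaussians. For a function $p$ of $y=(y_\bb)$, let $\hat p_\ba$, $\ba\in\N_0^{\mathcal B}$, be its coefficients in the orthonormal Hermite basis. Those of degree one are $\hat p_\bb\coloneqq\E[p(y)y_\bb]$.

\begin{prop}\label{prop:density}
Let $\eta>0$ and let $n$ be large. There is $p\ge0$ with $\E p(y)\le1$ such that:
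\begin{enumerate}
\item[(i)] $\hat p_\bb\asymp a_\bb$ and $\sum_\bb\hat p_\bb^{2/3}\ge(2n)^{1/3}\mathsf v^{-2/3}\bigl(I-\frac13(\Theta+\eta)n^{-2/3}\bigr)$.
\item[(ii)] $\abs{\hat p_\ba}\le C_{\abs\ba}\,a^\ba$, with constants independent of $n$.
\item[(iii)] Let $\bt\in[0,1]^d\cap n^{-1}\Z^d$ and $\tau\coloneqq n(\abs\bt-1)_+$. If $r\in[0,1]^{\mathcal B}$ satisfies $r_\bb\le e^{-h}$ whenever $\Delta_\bb\not\subset A_\bt$, then
\[
\sum_\ba\hat p_\ba^2r^\ba\le
\begin{cases}2\exp(C\tau^2/\sqrt n),&\tau\le n^{0.4},\\ 2\exp(\tau-n^{0.3}),&\tau>n^{0.4}.\end{cases}
\]
\end{enumerate}
\end{prop}

Both proofs use the notation
\[
\ell(A)\coloneqq\Xi(A)-n\mu(A),\qquad d\Q\coloneqq e^{\ell(\Delta)}d\Pp,\qquad G\coloneqq\Xi-2n\mu.
\]
The law of $G$ under $\Q$ is that of $\Xi$ under $\Pp$. On events determined by $\Xi|_A$, the density of $\Q$ is $e^{\ell(A)}$.

\paragraph{Proof strategy.}
\begin{enumerate}
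\item[(i)] \emph{The barrier.} The critical probabilities impose $\ell(A_\bt)\le n(\abs\bt-1)$ for all $\bt$. The $\Q$-mean of $\ell$ respects this barrier, and has room to spare away from $[s_*,1]^d$ (Lemma~\ref{lem:mass}).
\item[(ii)] \emph{Local problem.} On a window of length $n^{-1/3}$ near the diagonal, the barrier becomes a parabolic constraint on $d$ Brownian motions. Staying close to it costs probability at the rate $\lambda_d$ (Lemmas~\ref{lem:rate} and~\ref{lem:loops}).
\item[(iii)] \emph{Summation.} Probability spent on one window lowers the barrier on all later ones. Summing over the windows produces $\Theta n^{1/3}$.
\end{enumerate}

\subsection{The masses of the sets $A_\bt$}

The chamber $\Delta^i\coloneqq\{\theta_i=\theta_*\}$ is convex. By Brunn's theorem, $f^{1/(d-2)}$ is concave on $[1/d,1]$, and it vanishes at both ends. Hence the running average $(s-1/d)^{-1}\int_{1/d}^sf$ increases strictly up to a unique point $s_*$, where it equals $f$, and decreases afterwards. Moreover, $f$ is $C^1$ with $f'<0$ on $[s_*,1)$; for $d=3$, note that $s_*=2/3$. It follows that
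\begin{equation}\label{eq:chi}
\chi(s)\coloneqq\mu(\Delta^1\cap\{\theta_1\le s\})=\int_{1/d}^s\frac{f(x)}{f(x\vee s_*)}\,dx\le s-\frac1d,
\end{equation}
with strict inequality on $(1/d,s_*)$ and equality on $[s_*,1]$. Put
\[
A_\bt'\coloneqq\bigcup_i\bigl(\Delta^i\cap\{\theta_i\le t_i\}\bigr)\supset A_\bt,\qquad\delta(\bt)\coloneqq\mu(A'_\bt\setminus A_\bt).
\]

\begin{lemma}\label{lem:mass}
\begin{enumerate}
\item[(i)] $\mu(A_\bt)+\delta(\bt)\le\abs\bt-1$ on $[1/d,1]^d$, with equality on $[s_*,1]^d$.
\item[(ii)] $\delta(\bt\wedge s)\le\delta(\bt)$ for every $s$. As $\bt\to(s,\dots,s)$, locally uniformly in $s\in(1/d,1)\setminus\{1/2\}$,
\[
\delta(\bt)=(\kappa(s)+o(1))\,D(\chi(t_1),\dots,\chi(t_d)).
\]
\item[(iii)] For $s_0<s_*$ there is $c>0$ such that $\mu(A_\bt)\le(1-c)(\abs\bt-1)$ for all $\bt\in[0,1]^d$ with $\abs\bt>1$ and $\min_it_i\le s_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
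Part (i) follows from $\mu(A'_\bt)=\sum_i\chi(t_i)$.

The set $A'_\bt\setminus A_\bt$ is the union of the sets $\Delta^i\cap\{t_j<\theta_j\le\theta_i\le t_i\}$, $i\ne j$. Each of them shrinks when $\bt$ is replaced by $\bt\wedge s$. Near $(s,\dots,s)$, each has mass $(f_2(s)/f(s\vee s_*)+o(1))(t_i-t_j)_+^2/2$, and the overlaps have mass $O((\osc\bt)^3)$. This proves (ii).

For (iii), let $x\coloneqq\abs\bt-1$. Then $A_\bt\subset\prod_i[t_i-x,t_i]$, so $A_\bt$ has volume at most $x^{d-1}$. We first show that $\mu(A_\bt)<x$. For $s\ge s_*$ we have $\mu(A_\bt)\le\mu(A_{\bt\wedge s})+\sum_i(t_i-s)_+$. It thus suffices to find $s\ge s_*$ with $\mu(A_{\bt\wedge s})<\abs{\bt\wedge s}-1$.

If $\abs{\bt\wedge s_*}\le1$, choose $s$ such that $\abs{\bt\wedge s}-1$ is positive and small. Such $s$ stay away from $1$, so the volume bound applies with bounded $\rho$. If $\abs{\bt\wedge s_*}>1$, take $s=s_*$ and $\bar s\coloneqq\abs{\bt\wedge s_*}/d\in(1/d,s_*)$. The volume of $A_\bt$ is symmetric and log-concave in $\bt$, and $\rho$ is constant on $A_{s_*}$. Hence $\mu(A_{\bt\wedge s_*})\le d\chi(\bar s)<d\bar s-1$.

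By compactness, it remains to treat small $x$. If $\max_it_i$ stays away from $1$, then $\mu(A_\bt)\le Cx^{d-1}$. Otherwise we may assume that $\theta_1>s_*\vee\frac12$ on $A_\bt$. In this region $\theta_1$ has density one under $\mu$, and $\mu$ is uniform on each section $\{\theta_1=s\}$. For $t_1-x\le s\le t_1-3x/4$, the section is a simplex of size at least $3x/4$, and its intersection with $A_\bt$ lies in a reflected simplex of size $x/4$. Therefore $\mu(A_\bt)\le3x/4+x/12$.
\end{proof}

\subsection{The confinement rate}

\begin{lemma}\label{lem:rate}
The limit $\lambda_m(\beta,\kappa)$ exists, and $Z_T\ge e^{-\lambda_mT}$ for every $T$. It is continuous on $(0,\infty)^2$ and satisfies $0<\lambda_m(\beta,\kappa)\le\lambda_m(\beta,0)=m\alpha_1\beta^{2/3}$. In particular, $0<\Theta<\infty$.
\end{lemma}

\begin{proof}
Restricting the maximum in~\eqref{eq:Z} to subintervals gives $Z_{T+T'}\le Z_TZ_{T'}$. Hence $\lambda_m=\sup_T(-T^{-1}\log Z_T)>0$. Clearly $\lambda_m(\beta,\kappa)\le\lambda_m(\beta,0)=m\lambda_1(\beta,0)$.

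For $m=1$, let $\mathcal A=-\partial_x^2+\beta x$ on $(0,\infty)$ with the Dirichlet condition. Its lowest eigenvalue is $\alpha_1\beta^{2/3}$, with a positive eigenfunction. Put $z_T(x)\coloneqq\E[\exp(-\beta\int_0^T(x-W_1));M_T\le x]$. By Fubini's theorem and the Feynman--Kac formula,
\[
\frac{Z_T}{\beta T}=\int_0^\infty z_T(x)\,dx=\langle z_1,e^{-(T-2)\mathcal A}z_1\rangle\qquad(T\ge2).
\]
Since $0<z_1\in L_2$, this identifies $\lambda_1$.

Finally, $\lambda_m$ is concave in $\beta$ by H\"older's inequality, and $\lambda_m(\beta,\kappa)=\kappa^{2/3}\lambda_m(\beta/\kappa,1)$ by Brownian scaling. This gives continuity.
\end{proof}

The next lemma realizes this rate with bridges that can be concatenated.

\begin{lemma}\label{lem:loops}
Let $m\ge1$ and $\beta,\kappa,\eta'>0$. For $\mathsf A\ge0$, let $\mathcal E$ be the set of paths $\omega\colon[0,T]\to\R^m$ with $\omega(0)=\omega(T)=0$ such that
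\begin{enumerate}
\item[(a)] $\abs{\omega_i}\le T^{5/4}$, and $\abs{\omega_i(u)}\le\eta'$ if $\min(u,T-u)\le T^{3/4}$;
\item[(b)] $\sum_i\omega_i(u_i)\le\kappa D(\bu)+\eta'$ for all $\bu\in[0,T]^m$;
\item[(c)] $\int_0^T\sum_i\omega_i\ge-\mathsf A$.
\end{enumerate}
For every large $T$ there is $\mathsf A$ such that the bridge $W(u)-uW(T)/T$ lies in $\mathcal E$ with a probability $\mathsf p$ satisfying $-\log\mathsf p+\beta\mathsf A\le(\lambda_m(\beta,\kappa)+\eta')T$.
\end{lemma}

\begin{proof}
Put $\iota\coloneqq T^{-1/20}$. Since $Z_T\ge e^{-\lambda_mT}$, there is an integer $0\le\mathsf A_0\le CT$ such that $\int_0^T(M_T-S)\le\mathsf A_0$ with probability at least $T^{-C}e^{\beta\mathsf A_0-\lambda_mT}$. A bound of this form survives the following restrictions.

First, require $\abs{W_i}\le T^{6/5}$, which fails with probability $O(e^{-cT^{7/5}})$. Second, $M_T-S$ exceeds $T^{1/4}$ for a total time $O(T^{3/4})$. By Fubini's theorem we may thus require $M_T-S\le T^{1/4}$ at the times $u_0$ and $T-u_0$, for a deterministic $u_0\in[T^{4/5},2T^{4/5}]$. Third, let $V\coloneqq W-W(u_0)$. By pigeonholing, we may require $M_T-S(u_0)\in[y,y+\iota]$ and $\norm{V(T-u_0)-z}_\infty\le\iota$ for deterministic $y$ and $z$. Both $y$ and $y-\sum_iz_i$ lie in $[-C\iota,2T^{1/4}]$.

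On this event, the restriction of $V$ to $[u_0,T-u_0]$ satisfies
\[
\sum_iV_i(u_i)-y\le\kappa D(\bu)+\iota,\quad
\int\Bigl(y-\sum_iV_i\Bigr)\le\mathsf A_0,\quad
\abs{V_i}\le2T^{6/5},\quad\norm{V(T-u_0)-z}_\infty\le\iota.
\]
The probability of these four conditions is symmetric and log-concave in $z$. We may therefore replace every $z_i$ by the mean $\bar z$.

Define $\psi$ on the end intervals $[0,u_0]$ and $[T-u_0,T]$ as follows. It equals $-y/m$ at $u_0$ and $\bar z-y/m$ at $T-u_0$, vanishes at distance at least $\sqrt T$ from these points, and is linear in between. Then $\psi\le C\iota$ and $\abs{\psi'}\le CT^{-1/4}$. Impose the four conditions, and require that on each end interval the increments of all $W_i$ stay within $\iota$ of those of $\psi$. The new requirement is independent of $V|_{[u_0,T-u_0]}$. By the Cameron--Martin formula and the Brownian small ball estimate, it has probability at least $\exp(-CT^{4/5}\iota^{-2})=e^{-o(T)}$.

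The bridge $\omega$ now satisfies $\omega_i=\psi+O(\iota)$ on the end intervals and $\omega_i=V_i-y/m+O(\iota)$ in between. This gives (a), and (c) with $\mathsf A=\mathsf A_0+o(T)$. Condition (b) is clear if all $u_i$ lie in one end interval. Otherwise, let $\tilde u_i$ be the point of $[u_0,T-u_0]$ nearest to $u_i$, and let $x\coloneqq\max_i\abs{u_i-\tilde u_i}$. Then $D(\bu)\ge D(\tilde\bu)+x^2$, so that
\[
\sum_i\omega_i(u_i)-\kappa D(\bu)\le C\iota+CT^{-1/4}x-\kappa x^2\le\eta'.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cover}}

Divide $[s_*,1]$ into $n$ equal intervals. Let the measure $\nu_n$ place the decrease of $w$ over each interval at its right endpoint, and put $w_n\coloneqq\int\mathbf 1_{A_s}\,\nu_n(ds)$. Then $w\le w_n\le w(s_*)$ and $\int w_n\,d\mu=I+O(1/n)$. Hence
\begin{equation}\label{eq:value}
\int w_n\,d\Xi=2nI+O(1)+\int G(A_s)\,\nu_n(ds).
\end{equation}
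Fix $T$ and choose grid points $s_*=x_0<\dots<x_N=1$ with spacings $(1+o(1))Tn^{-1/3}$. Let $\mathsf M_j$ be the maximum of $G(A_\bt)-n\delta(\bt)$ over the grid points $\bt\in[x_{j-1},x_j]^d$. For $1\le j<N$, put
\[
X_j\coloneqq\frac1{w(x_j)}\int_{(x_{j-1},x_j]}\bigl(\mathsf M_j-G(A_s)\bigr)\nu_n(ds),\quad
c_j\coloneqq-\log\E_\Q e^{-X_j},\quad J_j\coloneqq\sum_{i\le j}(c_i-X_i),
\]
and $J_0\coloneqq0$. We have $X_j,c_j\ge0$. Since $X_j$ depends only on the noise in $A_{x_j}\setminus A_{x_{j-1}}$, the $X_j$ are independent under $\Q$, and $\E_\Q e^{J_j}=1$.

For a grid point $\bt\in[x_{j-1},x_j]^d$, let $E$ be the event $G(A_\bt)-n\delta(\bt)+J_{j-1}>n^{0.3}$. It is determined by $\Xi|_{A_\bt}$. By Lemma~\ref{lem:mass}(i), it says that $\ell(A_\bt)+J_{j-1}>n(\abs\bt-1)+n^{0.3}$. Since $\E e^{\ell(A_\bt)+J_{j-1}}=1$, Markov's inequality gives the required bound on $\Pp(E)$. Outside these events, $\mathsf M_j\le n^{0.3}-J_{j-1}$ for all $j$. Summation by parts and $w(1)=0$ yield
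\begin{align*}
\int G(A_s)\,\nu_n(ds)&\le\sum_{j\le N}\bigl(w(x_{j-1})-w(x_j)\bigr)(n^{0.3}-J_{j-1})-\sum_{j<N}w(x_j)X_j\\
&=w(s_*)n^{0.3}-\sum_{j<N}w(x_j)c_j.
\end{align*}

Suppose that $x_j\to s\in(s_*,1)\setminus\{1/2\}$ as $n\to\infty$, and write $t_i=x_{j-1}+n^{-1/3}u_i$. Under $\Q$ we have $G(A'_\bt)-G(A_{x_{j-1}})=n^{1/3}\sum_iW_i(u_i)$, with Brownian motions as in~\eqref{eq:Z}. Lemma~\ref{lem:mass}(ii) gives $n\delta(\bt)=n^{1/3}(\kappa(s)D(\bu)+o(1))$. In particular, $G(A'_\bt\setminus A_\bt)$ has variance $O(n^{1/3})$, so its maximal modulus over the grid is $o(n^{1/3})$ in probability. Thus $X_j$ converges in law to $\beta(s)\int_0^T(M_T-S)$, and $c_j\to-\log Z_T$, with the parameters $\beta(s),\kappa(s)$.

Fatou's lemma, first in $n$ and then in $T$, shows that $\sum_jw(x_j)c_j\ge(\Theta-\eta/2)n^{1/3}$ for a suitable $T$ and all large $n$. By~\eqref{eq:value}, $\int w_n\,d\Xi\le M$. We finish by adding the images of all events under $\Xi\mapsto-\Xi$.\qed

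\subsection{Proof of Proposition~\ref{prop:density}}

\emph{Step 1: parameters.}
Take $s_0\in(1/d,s_*)$ close to $s_*$. If $s_*\ge1/2$, let $s_1\coloneqq s_0$. Otherwise take $s_1\in(s_*,1/2)$ close to $1/2$. Recall that $\kappa>0$ on $(1/d,1/2)$ and $\kappa=0$ on $[1/2,1)$. By Lemma~\ref{lem:rate}, we can choose these points, a number $c_0>0$, and step functions $\beta^\circ>0$ and $\kappa^\circ$ such that $0<\kappa^\circ\le(1-2c_0)\kappa$ on $(s_0,s_1]$, $\kappa^\circ=0$ on $(s_1,1]$, and
\begin{equation}\label{eq:steps}
\int_{s_0}^1\max\bigl(w,\abs{w'}/\beta^\circ\bigr)\,\lambda_d(\beta^\circ,\kappa^\circ)\,d\chi\le\Theta+\eta/4.
\end{equation}
Indeed, take $\beta^\circ=1$ on $[s_0,s_*]$ and near $1$, and approximate $\beta$ and $\kappa$ elsewhere. By the two statements in Lemma~\ref{lem:mass}(ii),
\begin{equation}\label{eq:quadratic}
\delta(\bt)\ge c\,\osc(\bt\wedge s_1)^2\qquad\text{for }\bt\in[s_0,1]^d.
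\end{equation}
Next we fix a small $\eta'>0$, and after that a large $T$.

\medskip\noindent\emph{Step 2: a new law for the noise.}
Put $u(s)\coloneqq n^{1/3}(\chi(s)-\chi(s_0))$ and
\[
W_i(u(s))\coloneqq n^{-1/3}G(\Delta^i\cap\{\theta_i\le s\}).
\]
Under $\Q$ these are independent Brownian motions with variance $2$ per unit time, and $\Var W_i(0)\asymp n^{1/3}$. We continue them beyond $u(1)$ and prescribe a different law for them.

Let $\zeta$ be uniform on $[0,T]$, and cover $[0,u(1)]$ by the windows $[kT-\zeta,(k+1)T-\zeta]$, $k\ge0$. The $k$-th window has the parameters $\beta^\circ(s),\kappa^\circ(s)$, where $u(s)=\min((k+1)T,u(1))$. We call it \emph{coupled} if $s\le s_1$. On a coupled window, let $\omega$ be the bridge conditioned on the set $\mathcal E$ of Lemma~\ref{lem:loops} with $m=d$. On any other window, let the $\omega_i$ be independent, each conditioned on $\mathcal E$ with $m=1$, so that $\omega_i\le\eta'$. The bridges of different windows are independent.

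In both cases, let $\mathsf p$ be the probability of the whole conditioning event, and let $\mathsf A$ be the resulting bound for $-\int\sum_i\omega_i$. Define $H\ge0$ on the window by $e^{HT}=(5\sqrt T/\eta')^d/\mathsf p$. For large $T$,
\begin{equation}\label{eq:HA}
H+\beta^\circ\mathsf A/T\le\lambda_d(\beta^\circ,\kappa^\circ)+2d\eta'.
\end{equation}
Let $z_i$ interpolate linearly between independent uniform values in $[-4\eta',-3\eta']$ at the window endpoints, and set
\begin{equation}\label{eq:newlaw}
W_i\coloneqq\omega_i+z_i-\frac{J}{dn^{1/3}},\qquad J(u)\coloneqq\int_{-\zeta}^uH.
\end{equation}
These paths are bounded by a constant. Also $J=J^0+O(1)$, where $J^0$ corresponds to $\zeta=0$.

A Brownian motion on a window consists of a bridge and an independent increment, whose density exceeds $1/(5\sqrt T)$ on $[-1,1]$. Given $\zeta$, the law~\eqref{eq:newlaw} therefore has a density with respect to $\Q$. It is the product of a factor at most $n^C$ for the initial value and a conditional density at most $e^{HT}$ for each window. On an uncoupled window, the latter splits into $d$ conditional densities, each at most $e^{HT/d}$.

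Now cut each chamber $\Delta^i$, according to the value of $\theta_i$, into \emph{slabs} $F$. The first slab is $\{\theta_i\le s_0\}$, and the others have mass $\mu(F)\asymp n^{-1/2}$. Let $q$ be the density, with respect to $\Q$, of the law of the slab values $(G(F))_F$ under~\eqref{eq:newlaw}. Put $d\bar\Q\coloneqq q\,d\Q$. With $v_F\coloneqq2n\mu(F)$, we have $\bar\Q$-almost surely
\begin{equation}\label{eq:slab}
\abs{G(F)}\le Cn^{1/3}\le Cn^{-1/6}v_F,\qquad\abs{\Xi(F)}\le2v_F.
\end{equation}
For $\bt\in[s_0,1]^d$, the values of the slabs meeting $A_\bt$ are determined by the paths $W_i$ up to the times $u(t_i)+1$. Multiplying the factors of the windows involved gives
\begin{equation}\label{eq:information}
\log\E_\Q\bigl[q\bigm|\Xi|_{A_\bt}\bigr]\le\mathcal J(\bt)\coloneqq\frac1d\sum_iJ^0(u(t_i))+Cn^{1/3}\sqrt{\delta(\bt)}+C\log n.
\end{equation}
Here the coupled windows are counted up to the largest of the times. By~\eqref{eq:quadratic}, the middle term covers the excess. For all other $\bt$, the same inequality holds with $\mathcal J(\bt)\coloneqq Cn^{1/3}$.

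\medskip\noindent\emph{Step 3: the barrier.}
Let $\mathcal G$ be the event that $\max_\bb\abs{y_\bb}\le n$ and
\begin{equation}\label{eq:good}
\ell(A_\bt)+\mathcal J(\bt)\le\tau-n^{0.3}\qquad\text{for all $\bt$ as in (iii) with }\tau>n^{0.4}.
\end{equation}
We claim that $\bar\Q(\mathcal G^c)\le e^{-c\log^2n}$.

First, let $\bt\in[s_0,1]^d$, and let $u_i\ge0$ satisfy $\abs{u_i-u(t_i)}\le Cn^{-1/6}$. Then
\begin{equation}\label{eq:glue}
\sum_i\omega_i(u_i)\le(1-c_0)n^{2/3}\delta(\bt)+(d+1)\eta'.
\end{equation}
Indeed, if $\osc(\bu\wedge u(s_1))\ge T^{3/4}$, then~\eqref{eq:quadratic} gives $n^{2/3}\delta(\bt)\ge cT^{3/2}$ with $c$ independent of $T$, and (a) suffices. Suppose that the oscillation is smaller. If some $u_i$ lies in a coupled window, farther than $T^{3/4}$ from its ends, then all $u_i$ lie in that window, and we use (b) and Lemma~\ref{lem:mass}(ii). In the remaining case, $\omega_i(u_i)\le\eta'$ for every $i$.

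Given the slab values, $G(A)$ is Gaussian with mean $\sum_FG(F)\mu(A\cap F)/\mu(F)$ and variance at most $2n\mu(A)$. For $\bt\in[s_0,1]^d$, the set $A'_\bt$ cuts at most $d$ slabs, all of them thin. The conditional variance of $G(A'_\bt)$ is thus $O(\sqrt n)$, and its conditional mean is a convex combination of numbers $n^{1/3}\sum_iW_i(u_i)$ with $\bu$ as in~\eqref{eq:glue}. Hence, outside an event of probability $e^{-c\log^2n}$, all grid points $\bt$ satisfy
\begin{align*}
\abs{G(A)}&\le Cn^{5/6}\mu(A)+\sqrt{n\mu(A)}\,\log n&&\text{for }A=A_\bt,\ A'_\bt\setminus A_\bt,\\
G(A'_\bt)&\le(1-c_0)n\delta(\bt)-\frac1d\sum_iJ^0(u(t_i))-2\eta'n^{1/3}&&\text{if }\bt\in[s_0,1]^d.
\end{align*}
For $\bt\in[s_0,1]^d$, these bounds give $G(A_\bt)+\mathcal J(\bt)\le n\delta(\bt)-\eta'n^{1/3}$. Since $\ell=G+n\mu$, Lemma~\ref{lem:mass}(i) yields~\eqref{eq:good}. For the other $\bt$, \eqref{eq:good} follows from the first bound, Lemma~\ref{lem:mass}(iii) and $\tau>n^{0.4}$. Finally, given the slab values, $y_\bb$ has variance at most one and mean at most $2a_\bb\le C\sqrt n$ in modulus. This proves the claim. We define
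\[
p(y)\coloneqq\E\bigl[e^{\ell(\Delta)}q\,\mathbf 1_{\mathcal G}\bigm|y\bigr].
\]

\medskip\noindent\emph{Step 4: proof of (iii).}
The joint density of two standard Gaussians $z,z'$ with correlation $r\in[0,1/2]$, relative to the independent pair, is at most
\begin{equation}\label{eq:mehler}
\exp\bigl(2r(1+\abs{zz'})\bigr).
\end{equation}
Let $A$ be the union of the cells $\Delta_\bb\subset A_\bt$ with $\bb\in\mathcal B$, and let $p_A$ be the conditional expectation of $p$ given their variables $y_\bb$. We may increase $r_\bb$ to $1$ on these cells. The sum in (iii) equals $\E[p(y)p(y')]$, where $y_\bb$ and $y'_\bb$ have correlation $r_\bb$. Since $p$ is supported in $[-n,n]^{\mathcal B}$, applying~\eqref{eq:mehler} to the other cells bounds this by $2\E p_A^2$.

If $\tau>n^{0.4}$, then \eqref{eq:information} and~\eqref{eq:good} give $p_A\le\exp(\tau-n^{0.3})$, and we use $\E p_A\le1$.

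Let $\tau\le n^{0.4}$. Since $\rho\le Cn^{(d-2)/2}$ on $A$, we have $n\mu(A)\le C\tau(\tau/\sqrt n)^{d-2}\le C\tau^2/\sqrt n$. Take two copies of $\Xi$ that agree on $A$ and are independent elsewhere. Then $\E p_A^2$ is at most the mean of the product of the two values of the density $e^{\ell(\Delta)}q$. This density is a function of the slab values, whose correlations are $r_F=\mu(A\cap F)/\mu(F)\le1/2$. By~\eqref{eq:slab} and~\eqref{eq:mehler}, the mean is at most $\exp(C\sum_Fr_Fv_F)=\exp(2Cn\mu(A))$.

\medskip\noindent\emph{Step 5: proof of (i) and (ii).}
Omitting $\mathbf 1_{\mathcal G}$ changes the Hermite coefficients of any fixed degree by less than every power of $1/n$, while $a_\bb\ge n^{-C}$. We may thus compute under $\bar\Q$. The covariances $a_{\bb F}\coloneqq\E[y_\bb\Xi(F)]$ are nonnegative, and $\sum_Fa_{\bb F}=a_\bb$. With $x_F\coloneqq\sum_\bb x_\bb a_{\bb F}$, conditioning on the slab values gives
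\[
\E_{\bar\Q}\exp\sum_\bb\Bigl(x_\bb y_\bb-\frac{x_\bb^2}2\Bigr)=\E_{\bar\Q}\exp\sum_F\Bigl(x_F\frac{\Xi(F)}{v_F}-\frac{x_F^2}{2v_F}\Bigr).
\]
By~\eqref{eq:slab}, this power series in $x$ is dominated coefficientwise by $\exp(2\langle x,a\rangle+\langle x,a\rangle^2)$. This proves (ii).

For (i), write the mean of $G$ under $\bar\Q$ as $2n\psi\,d\mu$, where $\psi$ is constant on slabs. On the first slabs, $\psi=O(n^{-2/3})$. On the others, $\psi$ is an average of $\frac12n^{-1/3}(\E W_i)'$, with $W_i$ from~\eqref{eq:newlaw}. Because of the random phase $\zeta$, the function $\E\omega_i$ is Lipschitz, and it is locally constant except within $2T$ of the boundedly many changes of parameters. Hence $\abs\psi\le Cn^{-1/3}$ and $\int\psi^2d\mu=O(1/n)$. Away from these changes, $\sum_i\E\omega_i\ge-\mathsf A/T$. Integrating the term with $J$ by parts, we obtain
\begin{align*}
2n^{2/3}\int w\psi\,d\mu&=\int_{s_*}^1\sum_i\E W_i(u(s))\,\abs{w'(s)}\,ds+o(1)\\
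&\ge-\int_{s_0}^1\bigl(wH+\abs{w'}\mathsf A/T\bigr)\,d\chi-4d\eta'w(s_*)-o(1)\ge-\Theta-\eta/2.
\end{align*}
The last step holds for small $\eta'$, by~\eqref{eq:steps} and~\eqref{eq:HA}.

Finally, $\E_{\bar\Q}y_\bb=\mathsf v^{-1/2}\int_{\Delta_\bb}(2n\rho)^{1/2}(1+\psi)\,d\theta\asymp a_\bb$. Jensen's inequality gives
\[
(\E_{\bar\Q}y_\bb)^{2/3}\ge(2n)^{1/3}\mathsf v^{-2/3}\int_{\Delta_\bb}\Bigl(1+\frac23\psi-\psi^2\Bigr)w\,d\mu.
\]
Summing over $\mathcal B$ and using~\eqref{eq:boundary} proves (i).\qed

\section{From the barrier problem to small deviations}\label{sec:sheet}

Fix $\eta>0$, let $h\coloneqq\lceil L^{1/4}\rceil$ and put $v\coloneqq(h/\pi)^{d-1}$. We will show that
\begin{equation}\label{eq:goal}
\Bigl|\frac{4\pi^{2d-2}\eps^2\phi(\eps)}{I^3n^{2d-1}}-1+\frac\Theta I\,n^{-2/3}\Bigr|\le\frac{\eta+o(1)}I\,n^{-2/3}
\qquad\text{for }n=2L+O(h).
\end{equation}
The statement does not depend on the choice of $n$ in this range. It is also unaffected by factors $1+O(1/n)$ in $\eps$. Since $\eta$ is arbitrary, it is Theorem~\ref{thm:main}(i).

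\subsection{The upper bound}

Let $n\coloneqq\lceil2L\rceil+(d+3)h$ and $U\coloneqq[1/n,1-1/n]^d$, and take $w_n$ and $M$ from Proposition~\ref{prop:cover}.

\medskip\noindent\emph{Step 1: change of measure.}
With independent standard Gaussians $g_\bk$ and $\omega_k\coloneqq\pi(k-1/2)$,
\[
B(\bx)=\sum_{\bk\in\N^d}\frac{g_\bk}{P_\bk}\prod_i\sqrt2\sin(\omega_{k_i}x_i),\qquad P_\bk\coloneqq\prod_i\omega_{k_i}.
\]
Assign each $\bk$ with $P_\bk\le e^{n-dh}$ to the index $\bb$ with $e^{(b_i-1)h}<\omega_{k_i}\le e^{b_ih}$ for $i<d$. Then $\abs\bb h\le n$, and $\omega_{k_i}\le e^{n\theta_i+h}$ for all $\theta\in\Delta_\bb$ and $i\le d$. Let $X_\bb$ be the corresponding part of the series. Put
\[
\sigma_\bb^2\coloneqq2n\int_{\Delta_\bb}w_n^2\,d\mu,\qquad m_\bb\coloneqq C_\bb\frac{vM^2}{2\eps^2\sigma_\bb^2}\ge\eps^{-2}.
\]
Here $C_\bb\coloneqq1+C/n$ if $\min_ib_i\ge2$ and $\abs\bb h\le n-(d+4)h$, and $C_\bb\coloneqq C$ otherwise. Let $\tilde\Pp$ be the Gaussian law under which the coefficients of $X_\bb$ have variances $(P_\bk^2+m_\bb^2)^{-1}$ instead of $P_\bk^{-2}$.

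For $a>0$ and $x\in[0,1]$, we have the classical formulas
\begin{align*}
\sum_k\frac{2\sin^2\omega_kx}{\omega_k^2+a^2}&=\frac{\sinh(ax)\cosh(a(1-x))}{a\cosh a}\le\frac{1+e^{-2a(1-x)}}{2a},\\
\sum_k\Bigl(\log\Bigl(1+\frac{a^2}{\omega_k^2}\Bigr)-\frac{a^2}{\omega_k^2+a^2}\Bigr)&=\log\cosh a-\frac a2\tanh a\le\frac a2.
\end{align*}
We apply them to the sums over $k_d$, with $a=m_\bb/\prod_{i<d}\omega_{k_i}$. Note that $a\ge e^{h-1}$ if $\abs\bb h\le n-(d+4)h$. For $i<d$, the sums of $1/\omega_k$ and of $2\sin^2(\omega_kx_i)/\omega_k$ over $e^{(b_i-1)h}<\omega_k\le e^{b_ih}$ are $O(h)$. If $b_i\ge2$ and $\bx\in U$, summation by parts bounds both by $(1+1/n)h/\pi$. Consequently, for a suitable constant in $C_\bb$,
\begin{equation}\label{eq:columnvariance}
\tilde\E X_\bb(\bx)^2\le C_\bb\frac v{2m_\bb}=\frac{\eps^2\sigma_\bb^2}{M^2}\qquad(\bx\in U),
\end{equation}
and the relative entropy $\mathsf H$ of $\tilde\Pp$ with respect to $\Pp$ is at most $\frac14\sum_\bb C_\bb vm_\bb$.

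Since $w_n^2\rho\ge\rho^{-1/3}$, the Cauchy--Schwarz inequality gives $\sigma_\bb^{-2}\le(2n\mathsf v^2)^{-1}\int_{\Delta_\bb}\rho^{1/3}d\theta$. By~\eqref{eq:boundary},
\begin{equation}\label{eq:entropy}
\mathsf H\le\bigl(1+O(n^{-3/4})\bigr)\frac{n^{2d-3}M^2I}{16\,\pi^{2d-2}\eps^2}.
\end{equation}
The variance of $\log(d\tilde\Pp/d\Pp)$ under $\tilde\Pp$ is at most $2\mathsf H$, because $x^2/2\le-\log(1-x)-x$ on $[0,1)$. By Chebyshev's inequality,
\begin{equation}\label{eq:change}
\tilde\Pp(E)\ge1/2\quad\Longrightarrow\quad\Pp(E)\ge\tfrac14\exp\bigl(-\mathsf H-\sqrt{8\mathsf H}\bigr).
\end{equation}

\medskip\noindent\emph{Step 2: a white noise at every point.}
We work under $\tilde\Pp$. Let $\theta(\bb)$ be the center of $\Delta_\bb$. Divide $U$ dyadically into boxes whose $i$-th side is comparable to $e^{-n\theta_i(\bb)-2h}$. On each box, let $\bar X_\bb$ be the value of $X_\bb$ at its center.

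The field $B-\sum_\bb X_\bb$ has variance at most $\eps^2e^{-2h}$, and each $X_\bb$ has variance at most $C\eps^2$ on the whole cube. The increments of these fields have variance at most that of the increments of the Brownian sheet. Dudley's entropy bound gives $\tilde\E\norm{B-\sum_\bb X_\bb}_\infty\le C\eps e^{-h}\sqrt n$ and $\tilde\E\norm{X_\bb}_\infty\le C\eps\sqrt n$. Bernstein's inequality gives $\abs{X_\bb-\bar X_\bb}\le Ce^{-h}\norm{X_\bb}_\infty$. Thus, with probability tending to one,
\begin{equation}\label{eq:discrete}
\sup_U\Bigl|B-\sum_\bb\bar X_\bb\Bigr|\le\eps/n.
\end{equation}

By~\eqref{eq:columnvariance}, we can add to $M\bar X_\bb(\bx)/\eps$ a multiple of an auxiliary Gaussian variable, constant on each box, to obtain a variable $Y_\bb(\bx)$ of variance exactly $\sigma_\bb^2$. With an auxiliary copy $\Xi'$ of $\Xi$, put
\[
\Xi_\bx\coloneqq\Xi'+\sum_\bb\frac{2n}{\sigma_\bb^2}\Bigl(Y_\bb(\bx)-\int_{\Delta_\bb}w_n\,d\Xi'\Bigr)\mathbf 1_{\Delta_\bb}w_n\,\mu.
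\]
Each $\Xi_\bx$ has the law of $\Xi$. The difference $\int w_n\,d\Xi_\bx-M\eps^{-1}\sum_\bb\bar X_\bb(\bx)$ depends only on $\bx$ and the auxiliary variables. Moreover, $\bx\mapsto\Xi_\bx|_{A_\bt}$ is constant on each box of a partition of $U$ into at most $e^{n\abs\bt+Ch}$ boxes, which we call $\bt$-boxes.

\medskip\noindent\emph{Step 3: resampling.}
Take further auxiliary copies $\Xi^{(1)},\Xi^{(2)},\dots$ of $\Xi$. Consider a word $(\bt^1,E^1),\dots,(\bt^l,E^l)$ of pairs from Proposition~\ref{prop:cover}. Put $\Xi^0_\bx\coloneqq\Xi_\bx$, and obtain $\Xi^j_\bx$ from $\Xi_\bx^{j-1}$ by replacing its restriction to $A_{\bt^j}$ with that of $\Xi^{(j)}$. The word is \emph{active} at $\bx$ if $\Xi^{j-1}_\bx\in E^j$ for all $j\le l$. By induction, $\Xi^j_\bx$ is a copy of $\Xi$ that is independent of the first $j$ conditions. So the word is active with probability $\prod_j\Pp(E^j)$.

Let $\bt$ be the coordinatewise maximum of the $\bt^j$. Activity and the correction $\int w_n\,d(\Xi_\bx-\Xi^l_\bx)$ are constant on $\bt$-boxes. Since all coordinates exceed $1/d$, we have $\abs\bt-1\le\sum_j(\abs{\bt^j}-1)$. The expected number of active pairs (word, box) of length $l$ is therefore at most $e^{n+Ch}(n^Ce^{-n^{0.3}})^l$.

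Hence, with probability tending to one, there are at most $e^{n-n^{0.3}/2}$ active pairs, and all have length less than $n$. By a Gaussian union bound, we may also assume that all their corrections are at most $n^2$ in modulus. The list of active pairs, with corrections rounded to integers, then has at most $\exp(\eps^{-2})$ possible values.

At each $\bx$, the list determines a longest active word, possibly empty, if ties are broken in a fixed order. For this word, $\Xi_\bx^l$ lies in none of the events, so $\abs{\int w_n\,d\Xi^l_\bx}\le M$. Now fix suitable values of all auxiliary variables and use~\eqref{eq:discrete}. We obtain at most $\exp(\eps^{-2})$ deterministic functions such that, with $\tilde\Pp$-probability at least $1/2$, the field $B$ is within $\eps(1+C/n)$ of one of them on $U$. By~\eqref{eq:change} and Anderson's inequality,
\[
-\log\Pp\bigl\{\sup\nolimits_U\abs B\le\eps(1+C/n)\bigr\}\le\mathsf H+\sqrt{8\mathsf H}+\eps^{-2}+\log4.
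\]
By Royen's inequality, scaling and~\eqref{eq:order}, adding the $d$ sets $\{x_i\le1/n\}$ to $U$ increases the left side by at most $d\phi(\eps\sqrt n)\le C\eps^{-2}n^{2d-2}$. Rescaling $[0,1-1/n]^d$ to the unit cube and inserting~\eqref{eq:entropy} gives the upper bound for $\phi$ in~\eqref{eq:goal}.

\subsection{A transport inequality}

\begin{lemma}\label{lem:transport}
Let $(\varphi_\nu)$ be a finite orthonormal system of continuous functions on $[0,1]^d$, and let $P_\nu,m_\nu>0$. Let $X=\sum_\nu P_\nu^{-1}g_\nu\varphi_\nu$ with a standard Gaussian vector $g$. Suppose that $\xi=\xi(g)$ is a random integrable function with
\[
\langle\xi,\varphi_\nu\rangle=\frac{m_\nu^2\,g_\nu}{\sqrt{P_\nu^2+m_\nu^2}}+\zeta_\nu,\qquad\E\zeta_\nu^2<\infty,\qquad\E[\zeta_\nu g_\nu]=0.
\]
Then
\[
-\log\Pp\{\norm X_\infty\le\eps\}\ge\frac12\sum_\nu\Bigl(\log\Bigl(1+\frac{m_\nu^2}{P_\nu^2}\Bigr)+\frac{m_\nu^2}{P_\nu^2+m_\nu^2}\Bigr)-\eps\,\E\norm\xi_1-\frac12\sum_\nu\frac{\E\zeta_\nu^2}{P_\nu^2}.
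\]
\end{lemma}

\begin{proof}
Denote the left side by $\Phi$. Let $z=z(g)$ be the increasing triangular map that transports $g$ to the coefficient vector of $X$ conditioned on $\norm X_\infty\le\eps$. It is bounded, and $z_\nu$ is $C^1$ in $g_\nu$. The change of variables formula gives
\[
\Phi=\E\sum_\nu\Bigl(\tfrac12P_\nu^2z_\nu^2-\tfrac12-\log(P_\nu\partial_\nu z_\nu)\Bigr).
\]
Put $\tau_\nu\coloneqq\E\partial_\nu z_\nu=\E[z_\nu g_\nu]$ and $z'_\nu\coloneqq z_\nu-\tau_\nu g_\nu$, which is orthogonal to $g_\nu$. We apply Jensen's inequality to the logarithms and add the mean of $\eps\norm\xi_1\ge\sum_\nu z_\nu\langle\xi,\varphi_\nu\rangle$. This yields
\[
\Phi+\eps\E\norm\xi_1\ge\sum_\nu\Bigl(\frac{P_\nu^2\tau_\nu^2-1}2-\log(P_\nu\tau_\nu)+\frac{m_\nu^2\tau_\nu}{\sqrt{P_\nu^2+m_\nu^2}}\Bigr)+\sum_\nu\E\Bigl[\frac{P_\nu^2(z_\nu')^2}2+z'_\nu\zeta_\nu\Bigr].
\]
The first summand is minimal at $\tau_\nu=(P_\nu^2+m_\nu^2)^{-1/2}$, and the second at $z'_\nu=-\zeta_\nu/P_\nu^2$.
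\end{proof}

\subsection{The lower bound}

Let $n\coloneqq\lceil2L+d\log L\rceil$, so that $e^n\asymp n^d\eps^{-2}$, and take $p$ from Proposition~\ref{prop:density}.

\medskip\noindent\emph{Step 1: a stationary field.}
For $\bb\in\mathcal B$, let $\mathcal I_\bb$ consist of the $\bj\in\Z^d$ with
\[
(b_i-1)h<j_i\le b_ih\quad(i<d),\qquad n-\tfrac34\log n\le\abs\bj\le n+2d\log n.
\]
Then $j_i\ge h/2$ and $\abs{j_i-n\theta_i}\le dh$ for all $i\le d$ and $\theta\in\Delta_\bb$. The block $\bj$ consists of the $\bk\in\N^d$ with $e^{j_i-1}<2\pi k_i\le e^{j_i}$. Each such $\bk$ carries $2^d$ modes $\varphi_\nu$, namely the products of the functions $\sqrt2\cos(2\pi k_ix_i)$ and $\sqrt2\sin(2\pi k_ix_i)$. For these we put $P_\nu=P_\bk\coloneqq\prod_i2\pi k_i$, and we write $\nu\in\bb$ if $\bj\in\mathcal I_\bb$. Let $X\coloneqq\sum_\nu P_\nu^{-1}g_\nu\varphi_\nu$, summed over all these modes.

A trigonometric polynomial $F$ on $[0,1]$ with frequencies at least $n^2$ satisfies $nF(0)^2+\norm{F'}_2^2\le(1+1/n)\norm{F'}_2^2$. The left side is the squared Cameron--Martin norm for standard Brownian motion on $[1/n,1+1/n]$. Taking tensor products, we see that the covariance of $X$ is dominated by that of $(1+1/n)^{d/2}B$ on $[1/n,1+1/n]^d$. By Anderson's inequality and scaling,
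\begin{equation}\label{eq:comparison}
\phi(\eps)\ge-\log\Pp\{\norm X_\infty\le(1+1/n)^d\eps\}.
\end{equation}
For $ce^n\le m\le Cn^de^n$, we compare the sums over $k_d$ with integrals and obtain
\begin{equation}\label{eq:sums}
\sigma_\bb(m)^2\coloneqq\sum_{\nu\in\bb}\frac1{P_\nu^2+m^2}\simeq\frac v{2m},\qquad\sum_{\nu\in\bb}\log\Bigl(1+\frac{m^2}{P_\nu^2}\Bigr)\simeq vm.
\end{equation}
Here $\simeq$ means equality up to a factor $1+O(n^{-3/4}\log n)$. The main error comes from the lower cutoff on $\abs\bj$.

\medskip\noindent\emph{Step 2: the test function.}
Put $\Lambda\coloneqq(v/2)^2\eps^{-3}\bigl(\sum_\bb\hat p_\bb^{2/3}\bigr)^3\asymp n^{2d-1}\eps^{-3}$, and define $m_\bb$ by $m_\bb^2\sigma_\bb(m_\bb)=\Lambda\hat p_\bb$. By~\eqref{eq:sums}, $m_\bb\simeq(2/v)^{1/3}(\Lambda\hat p_\bb)^{2/3}$. This is of order $e^n\rho^{1/3}$ on $\Delta_\bb$, and so it lies in the admissible range. The fields
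\[
Y_\bb\coloneqq\sigma_\bb(m_\bb)^{-1}\sum_{\nu\in\bb}(P_\nu^2+m_\bb^2)^{-1/2}g_\nu\varphi_\nu
\]
are independent and stationary on the torus, with variance one. Let $r_\bb(\bx)$ be their correlation functions, and set
\[
\xi(\bx)\coloneqq\tfrac12\Lambda\bigl(p(Y(\bx))-p(-Y(\bx))\bigr).
\]
Then $\E\norm\xi_1\le\Lambda$, and the first Wiener chaos of $\xi$ is $\Lambda\sum_\bb\hat p_\bb Y_\bb$. Hence Lemma~\ref{lem:transport} applies with $m_\nu=m_\bb$ for $\nu\in\bb$. Its first term is $\simeq\frac34v\sum_\bb m_\bb\simeq\frac32\eps\Lambda$. With~\eqref{eq:comparison}, we get
\begin{equation}\label{eq:almost}
\phi(\eps)\ge\bigl(1-o(n^{-2/3})\bigr)\frac{\eps\Lambda}2-\frac{\Lambda^2}2\int R\,\mathcal K\,d\bx,
\end{equation}
where
\[
R(\bx)\coloneqq\sum_{\abs\ba\ge3\text{ odd}}\hat p_\ba^2\,r(\bx)^\ba,\qquad
\mathcal K(\bx)\coloneqq\sum_\bk P_\bk^{-2}\prod_i2\cos(2\pi k_ix_i),
\]
and $\bk$ runs over all the blocks. Proposition~\ref{prop:density}(i) gives
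\[
\frac{\eps\Lambda}2\ge\frac{n^{2d-1}}{4\pi^{2d-2}\eps^2}\Bigl(I-\frac{\Theta+\eta}3\,n^{-2/3}\Bigr)^3.
\]
Since $\Lambda/\eps\asymp e^{2n}/n$, the lower bound in~\eqref{eq:goal} follows from~\eqref{eq:almost} once we show that
\begin{equation}\label{eq:chaos}
\int\abs{R\,\mathcal K}\,d\bx\le e^{-2n}n^{1/4}(\log n)^C.
\end{equation}

\medskip\noindent\emph{Step 3: proof of~\eqref{eq:chaos}.}
Group the points $\bx$ by the vector $\bu\in\N_0^d$ with $u_i\coloneqq\lfloor-\log\operatorname{dist}(x_i,\Z)\rfloor$. Each group has measure at most $Ce^{-\abs\bu}$. Put $\vartheta\coloneqq e^{-(n-\abs\bu)_+/2}$ and $\vartheta_\bj\coloneqq e^{-\abs{(\bj-\bu)_+}/2}$. For $m\ge0$, summation by parts in each variable gives
\[
\Bigl|\sum_{\bk\text{ in block }\bj}\frac{\prod_i2\cos(2\pi k_ix_i)}{P_\bk^2+m^2}\Bigr|\le\frac{Ce^{\abs\bj}}{e^{2\abs\bj}+m^2}\,\vartheta_\bj^2.
\]
Since $m_\bb\ge ce^n$ and $\min(1,e^{\abs\bj-n})\vartheta_\bj^2\le\min(\vartheta,\vartheta_\bj)^2\le\vartheta\vartheta_\bj$, it follows that
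\begin{equation}\label{eq:kernels}
\abs{r_\bb(\bx)}\le Ch^{1-d}\vartheta\sum_{\bj\in\mathcal I_\bb}\vartheta_\bj,\qquad
\abs{\mathcal K(\bx)}\le Ce^{-n}n^{3/4}\sum_\bj\vartheta_\bj\le e^{-n}n^d.
\end{equation}
We apply Proposition~\ref{prop:density}(iii) with $t_i\coloneqq\min(1,(u_i+2dh)/n)$, so that $\tau\le(\abs{\bu\wedge n}-n)_++Ch$. If $\Delta_\bb\not\subset A_\bt$, then $\vartheta_\bj\le e^{-dh/2}$ on $\mathcal I_\bb$, and hence $\abs{r_\bb}\le e^{-h}\vartheta/h$.

First let $\abs\bu>n+4d\log n$. If $\tau>n^{0.4}$, then $\abs R\le\exp(\abs{\bu\wedge n}-n-n^{0.3}/2)$. Otherwise $\abs R\le C\exp((\abs\bu-n)/2)$. These groups contribute $O(e^{-n}n^{-d})$ to $\int\abs R$, and thus $O(e^{-2n})$ to~\eqref{eq:chaos}.

Now let $\abs\bu\le n+4d\log n$. Then $\norm{\bj-\bu}_1\le2\abs{(\bj-\bu)_+}+C\log n$. Hence the sum of $\vartheta_\bj$ over $\bj$, and also its sum over these $\bu$, is at most $C(\log n)^d$. In particular, $\abs{r_\bb}\le\vartheta/h$ for all $\bb$. Applying (iii) to the vector $(h\abs{r_\bb}/\vartheta)_\bb$, with $\tau\le Ch$, bounds the terms of $R$ with $\abs\ba>4d+4$ by $C\vartheta^3n^{-d-1}$ in total.

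For the remaining terms, put $c_\bj\coloneqq h^{1-d}a_\bb^2\le Cn^{-1/2}$ for $\bj\in\mathcal I_\bb$. By~\eqref{eq:kernels}, $\sum_\bb a_\bb^2\abs{r_\bb}\le C\vartheta\sum_\bj c_\bj\vartheta_\bj\le1$. Proposition~\ref{prop:density}(ii) and H\"older's inequality now give
\[
\abs R\le\vartheta^3(\log n)^C\Bigl(\sum_\bj c_\bj^3\vartheta_\bj+n^{-d-1}\Bigr).
\]
We have $e^{-\abs\bu}\vartheta^3\le e^{-n}$, and by Jensen's inequality
\[
\sum_\bj c_\bj^3\le Cn^{5-2d}\log n\int_{\theta_*\le1-n^{-1/2}}\rho^3\,d\theta\le Cn^{(5-2d)/2}\log n\le Cn^{-1/2}\log n.
\]
So these groups contribute at most $e^{-n}n^{-1/2}(\log n)^C$ to $\int\abs R$. On them, $\abs{\mathcal K}\le e^{-n}n^{3/4}(\log n)^C$. This proves~\eqref{eq:chaos}, and with it Theorem~\ref{thm:main}(i).\qed

\section{The planar sheet}\label{sec:plane}

Let $d=2$. Denote by $\Pi_1$ and $\Pi_2$ linear interpolation on the grid $\{0,1/N,\dots,1\}$ in the first and second variable, and put $F_N(r)\coloneqq-\log\Pp\{\norm{\Pi_1B}_\infty\le r\}$. By scaling, this event says that a standard Brownian motion in $\R^N$ stays in
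\[
\Omega_N\coloneqq\{z:\abs{z_1+\dots+z_i}\le1\text{ for all }i\le N\}
\]
up to time $1/(Nr^2)$. Let $Nb_N$ be the principal Dirichlet eigenvalue of $-\frac12\nabla^2$ on $\Omega_N$. Then
\begin{equation}\label{eq:eigen}
b_N(r^{-2}-N)\le F_N(r)\le b_Nr^{-2}.
\end{equation}
The upper bound holds because the origin is the best starting point, by Anderson's inequality. The lower bound follows from the $L_2$ norm of the killed semigroup, since the heat kernel $p_1$ at time one satisfies $\norm{p_1}_2^2\operatorname{vol}\Omega_N=(4\pi)^{-N/2}2^N\le1$. Taking $r^{-2}=2N$ and using $F_N\le\phi$ and~\eqref{eq:order}, we get $b_N\le C\log^3N$ for $N\ge2$.

The field $B-\Pi_1B$ is independent of $\Pi_1B$ and consists of $N$ independent strips. The covariance of each strip is dominated by that of a rescaled sheet. Therefore
\[
F_{NN'}(r+r')\le F_N(r)+NF_{N'}(r'\sqrt N),\qquad\phi(r+r')\le F_N(r)+N\phi(r'\sqrt N).
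\]
In the first inequality, we let $r,r'\to0$ with the optimal ratio. In the second, we take $r'=\eps/L$ and use $\sup_{x\ge1}x^2\phi(x)<\infty$. By~\eqref{eq:eigen}, this gives
\begin{align}
b_{NN'}^{1/3}&\le b_N^{1/3}+b_{N'}^{1/3},\label{eq:subadditive}\\
\eps^2\phi(\eps)&\le(1+C/L)\,b_N+CL^2\qquad\text{for all }N\ge L^2/\eps^2.\label{eq:planeupper}
\end{align}
The remainder estimate comes from the following reverse inequality.

\begin{lemma}\label{lem:reverse}
For small $\eps$ and $N=\lceil L/\eps\rceil$, we have $\eps^2\phi(\eps)\ge8b_N-CL^2\log L$.
\end{lemma}

\begin{proof}
Put $V\coloneqq\Pi_1(1-\Pi_2)B$ and $V'\coloneqq(1-\Pi_1)\Pi_2B$. The fields $V$, $V'$, $\Pi_1\Pi_2B$ and $(1-\Pi_1)(1-\Pi_2)B$ are independent. Hence $e^{-\phi(\eps)}\le\Pp\{\norm{V+V'}_\infty\le\eps\}$.

Let $V_{ij}$ be the restriction of $V$ to $\{i/N\}\times[j/N,(j+1)/N]$, and let $V'_{ij}$ be the restriction of $V'$ to $[i/N,(i+1)/N]\times\{j/N\}$. For $0\le i,j<N$, the variable
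\[
\delta_{ij}\coloneqq\norm{V_{i+1,j}-V_{ij}}_\infty+\norm{V'_{i,j+1}-V'_{ij}}_\infty
\]
has mean $O(1/N)$. By Royen's inequality, adding the condition $\sum_{i,j}\delta_{ij}\le CN$ to the event $\norm{V+V'}_\infty\le\eps$ loses at most a factor of two. On the resulting event, $V_{ij}$ and $V'_{ij}$ take values in $[-\eps,\eps]$, because $V'$ vanishes on vertical grid lines and $V$ on horizontal ones. As they depend on different variables, the half-lengths of their ranges add up to at most $\eps+\delta_{ij}$.

Enlarge all ranges to the nearest intervals with endpoints in $N^{-1}\Z$. There are at most $(CL)^{4N^2}$ outcomes. In each of them, the half-lengths $r_{ij}$ and $r'_{ij}$ have averages $r$ and $r'$ with $r+r'\le\eps+C/N$. By independence and Anderson's inequality, the outcome has probability at most $\Psi\Psi'$. Here $\Psi\coloneqq\Pp\{\norm{V_{ij}}_\infty\le r_{ij}\text{ for all }i,j<N\}$, and $\Psi'$ is the analogue for $V'$.

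To replace the $r_{ij}$ by their average, put $\tilde V_{ij}\coloneqq V_{ij}-V_{Nj}/2$. The rows indexed by $j$ are independent and identically distributed. Within a row, the covariance is proportional to $\frac14-\abs{i-i'}/(2N)$. So the law of $(\norm{\tilde V_{ij}}_\infty)_{0\le i,j<N}$ is invariant under cyclic shifts of either index. By log-concavity, averaging the radii can only increase the probability for $\tilde V$. The event $\max_j\norm{V_{Nj}}_\infty\le1/N$ has probability at least $e^{-CN^2}$. Applying Royen's inequality with this event twice, we obtain
\[
\Psi\le e^{CN^2}\Pp\bigl\{\max\nolimits_{i,j}\norm{\tilde V_{ij}}_\infty\le r+1/N\bigr\}\le e^{2CN^2}\Pp\{\norm V_\infty\le r+2/N\}.
\]
The density of the grid values of $B$ is at least $(cN)^{N^2}$ on $[-1/N,1/N]^{N^2}$. Thus $\norm{\Pi_1\Pi_2B}_\infty\le1/N$ with probability at least $e^{-CN^2}$. Since $\Pi_1B=V+\Pi_1\Pi_2B$, we conclude that $\Psi\le\exp(CN^2-F_N(r+3/N))$, and likewise for $\Psi'$. By~\eqref{eq:eigen} and the convexity of $r\mapsto r^{-2}$,
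\[
\phi(\eps)\ge8b_N(\eps+C/N)^{-2}-2Nb_N-CN^2\log L.
\]
The lemma follows from $b_N\le CL^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $b\coloneqq\inf_{N\ge2}b_N/\log^3N$ and $K_2\coloneqq8b$. Lemma~\ref{lem:reverse} gives
\[
\eps^2\phi(\eps)\ge K_2L^3-CL^2\log L.
\]
Applying~\eqref{eq:planeupper} along the powers of a fixed integer, together with~\eqref{eq:subadditive}, shows that $\limsup\eps^2\phi(\eps)/L^3\le K_2$. Hence $K_2>0$ by~\eqref{eq:order}, and $b_N/\log^3N\to b$ by Lemma~\ref{lem:reverse}.

For large $N$, choose $\eps$ with $L/\eps=N$. Lemma~\ref{lem:reverse} and~\eqref{eq:planeupper}, the latter with $N^2$ in place of $N$, yield
\[
\frac{b_N}{\log^3N}\le\frac{b_{N^2}}{\log^3(N^2)}+C\,\frac{\log\log N}{\log N}.
\]
Iterating along $N,N^2,N^4,\dots$ gives $b_N\le b\log^3N+C\log^2N\log\log N$. Inserting this into~\eqref{eq:planeupper} with $N=\lceil L^2/\eps^2\rceil$ proves $\eps^2\phi(\eps)\le K_2L^3+CL^2\log L$.
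\end{proof}

\end{document}
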